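\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\NP}{NP}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Fil}{Fil}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\Db}{\mathsf{D}^{\mathrm{b}}}
\newcommand{\tExt}{\widehat{\Ext}{}}

\title{Filtrations and the Euler pairing on complete intersections}
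\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\noindent We prove a sharp vanishing theorem for the Euler pairing on the singularity category of a local complete intersection, in terms of the filtration of this category by the Krull dimension of supports. No assumption is made on the characteristic. For isolated singularities we obtain Dao's conjecture that Hochster's theta pairing vanishes in even dimension, and the conjecture of Moore, Piepmeyer, Spiroff, and Walker that its analogue vanishes in codimension at least two. The main ingredient is a numerical Lefschetz theorem for Grothendieck groups, which comes from comparing the filtration by supports with the Postnikov filtration of \'etale K-theory.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Balmer \cite{Ba} showed how a dimension function on the spectrum of a tensor triangulated category filters the category, and Stevenson \cite{St} carried these filtrations over to singularity categories. Let $R$ be a local complete intersection of dimension $d$ and codimension $c\geq 1$. When $R$ has an isolated singularity, Stevenson obtains a spectral sequence for Tate cohomology with $c$ rows, each of period two. The top row governs the growth of $\Ext^i_R(M,N)$. We are concerned here with whether the even and odd entries of this row can differ in size.

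The difference is a familiar invariant. For a hypersurface it is the Herbrand difference, and its version for Tor is Hochster's pairing $\theta$ \cite{Ho}. In higher codimension the two versions are, up to normalisation, the invariants $h_c$ of Celikbas and Dao \cite{CD} and $\eta_c$ of Dao \cite{DaoAs}. For isolated singularities, Dao \cite{DaoDec} conjectured that $\theta$ vanishes when $d$ is even, and Moore, Piepmeyer, Spiroff, and Walker \cite{MPSW2} conjectured that $\eta_c$ vanishes when $c\geq 2$. Both statements are known for graded algebras over a field \cite{MPSW1},\cite{MPSW2} and for geometric rings in characteristic zero \cite{PV},\cite{BvS},\cite{WaCh}. Walker \cite{WaTh} also proved the first for special fibres of suitable families over a discrete valuation ring, which covers most cases in positive characteristic. To our knowledge both conjectures have remained open in general.

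We prove them as the bottom case of a theorem about every stage of the filtration by Krull dimension. Suppose the supports of $M$ and $N$ in the singularity category have dimensions at most $s$ and $s'$, where $0\leq s,s'<d$, and meet only in the closed point. Our main result, Theorem~\ref{thm_main}, says that the pairings vanish on $(M,N)$ whenever
\begin{displaymath}
\Big\lfloor \frac{d-s}{2}\Big\rfloor + \Big\lfloor \frac{d-s'}{2}\Big\rfloor > d-c,
\end{displaymath}
and so in particular whenever $s+s'<2c-2$. The inequality cannot be improved (Example~\ref{ex_sharp}), and we know of no earlier result with this bound for supports of positive dimension, even over $\mathbb{C}$. We also prove the conjecture of Dao and Kurano \cite{DK} that $\theta(M,-)$ vanishes on an isolated hypersurface singularity when $\dim M\leq d/2$ (Theorem~\ref{thm_small}). Their conjecture on the sign of $\theta$ in odd dimension is not addressed. As an application, under the hypotheses of the main theorem $c$ consecutive zeros in Tate cohomology force it to vanish, where in general one needs $c+1$.

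The idea that these pairings vanish because the link of the singularity has little cohomology is due to Buchweitz and van Straten \cite{BvS}. Walker \cite{WaTh} made it algebraic by means of higher K-theory and \'etale Chern classes. We follow them in spirit, but use neither a Milnor fibre nor a formula for the pairing in cohomology. Instead we deduce from theorems of Thomason and Gabber that a module which is free in low codimension is numerically equivalent, up to free modules, to a cycle of small dimension (Theorem~\ref{thm_lefschetz}). The Adams operations of Brown, Miller, Thompson, and Walker \cite{BMTW} let us apply this to each variable separately, and a deformation of the ring takes care of supports of positive dimension.

\section{Preliminary material}\label{sec_prelim}

We collect the definitions and the results from the literature that will be needed. All modules are finitely generated.

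Let $(R,\mm,k)$ be a local complete intersection of dimension $d$ and codimension $c\geq 1$. For a module $M$ we write $\NP(M)$ for the closed set of primes at which $M$ has infinite projective dimension. This is the support of $M$ in the singularity category, so $M$ lies in the stage $\mathit{\Gamma}_{\leq s}$ of the filtration of \cite[Theorem~5.1]{St} precisely when $\dim \NP(M)\leq s$. We call $M$ and $N$ \emph{transverse} if $\NP(M)\cap\NP(N)\subseteq\{\mm\}$.

For transverse modules $\Tor_i^R(M,N)$ and $\Ext^i_R(M,N)$ have finite length when $i>d$. In even degrees, and in odd degrees, the lengths are eventually given by polynomials of degree at most $c-1$ \cite{DaoAs},\cite{CD}. We set
\begin{displaymath}
\theta_R(M,N)=\lim_{j\to\infty}\frac{(c-1)!}{j^{c-1}}\Big(\len\Tor^R_{2j}(M,N)-\len\Tor^R_{2j+1}(M,N)\Big)
\end{displaymath}
and define $h_R(M,N)$ in the same way using Ext. For $c=1$ the first is Hochster's pairing, and in general $\theta_R=2^c\,c!\,\eta_c$.

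Consider a flat local extension of $R$ in which $\mm$ generates the maximal ideal. It changes neither these numbers nor the dimensions of $M$ and $\NP(M)$. We may therefore work in the following setting, which is in force until the end of Section~\ref{sec_weights}:
\begin{displaymath}
R=Q/(f_1,\dots,f_c),\qquad f=f_1,\qquad S=Q/(f),\qquad X=\Spec R.
\end{displaymath}
Here $Q$ is a complete regular local ring of dimension $n=d+c$ with algebraically closed residue field $k$, and the $f_i$ form a regular sequence. We assume $d\geq 1$. The next lemma is due to Dao \cite{DaoAs} and Celikbas and Dao \cite{CD}.

\begin{lem}\label{lem_change}
Transverse $R$-modules $M$ and $N$ are transverse over $S$, and we have $\theta_R(M,N)=\theta_S(M,N)$ and $h_R(M,N)=h_S(M,N)$.
\end{lem}
\begin{proof}
Suppose $c\geq 2$ and write $R=R'/(f_c)$. The modules are transverse over $R'$ because $R$ has finite projective dimension over $R'$. In the exact sequence
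\begin{displaymath}
\cdots\to\Tor^R_{i-1}\to\Tor^{R'}_i\to\Tor^R_i\to\Tor^R_{i-2}\to\Tor^{R'}_{i-1}\to\cdots
\end{displaymath}
the length of $\Tor_i^{R'}$ is $O(i^{c-2})$. Taking alternating sums of lengths gives
\begin{displaymath}
\sum_{n<i\leq 2j}(-1)^i\len\Tor_i^{R'}=\len\Tor^R_{2j}-\len\Tor^R_{2j-1}+O(j^{c-2}).
\end{displaymath}
The coefficients of $j^{c-1}$ show that $\theta_{R'}=\theta_R$, and we conclude by induction. The argument for Ext is the same.
\end{proof}

\subsection{Matrix factorizations}
Let $h\in Q$ and let $Z\subseteq \mathcal{V}(h)$ be closed. We write $K^Z(Q,h)$ for the Grothendieck group, tensored with $\QQ$, of the homotopy category of matrix factorizations of $h$ that are locally contractible outside $Z$. If $Z\cap W=\{\mm\}$ there is a pairing
\begin{displaymath}
K^Z(Q,f)\times K^W(Q,-f)\longrightarrow\QQ,\qquad \langle\alpha,\beta\rangle=\chi(\alpha\otimes_Q\beta),
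\end{displaymath}
where $\chi$ is the length of the even homology minus that of the odd homology.

An $S$-module $M$ determines a factorization $M^{\mathrm{st}}$ of $f$. It is locally contractible wherever $M$ has finite projective dimension over $S$, so in particular $R^{\mathrm{st}}$ is contractible. Changing the sign of one matrix turns it into a factorization of $-f$, for which we use the same notation. With the usual conventions one has $\langle M^{\mathrm{st}},\beta\rangle=\chi(M\otimes_Q\beta)$, and for transverse modules
\begin{equation}\label{eq_theta}
\theta_S(M,N)=\pm\langle M^{\mathrm{st}},N^{\mathrm{st}}\rangle .
\end{equation}
If $M$ is maximal Cohen--Macaulay over $R$ then $\Ext_S^{c-1}(M,S)\cong\Hom_R(M,R)$ is the only non-zero $\Ext^i_S(M,S)$. Thus the dual of $M^{\mathrm{st}}$ is a shift of $\Hom_R(M,R)^{\mathrm{st}}$, and
\begin{equation}\label{eq_h}
h_S(M,N)=\pm\,\theta_S(\Hom_R(M,R),N).
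\end{equation}

Fix a prime $p$ invertible in $Q$, and note that $Q$ contains the $p$th roots of unity. The cyclic Adams operation of \cite{BMTW} is a linear endomorphism $\psi$ of each $K^Z(Q,h)$ with the following properties.
\begin{itemize}
\item[(A1)] It commutes with enlarging $Z$ and with extension of scalars.
\item[(A2)] If $Z\cap W=\{\mm\}$ then $\langle\psi\alpha,\psi\beta\rangle=p^n\langle\alpha,\beta\rangle$. Indeed, $\psi$ is multiplicative, and $\chi\psi=p^n\chi$ on $K^{\{\mm\}}(Q,0)$.
\item[(A3)] The space $K^{\mathcal{V}(f)}(Q,f)$ is the direct sum of the eigenspaces of $\psi$ for the eigenvalues $p^j$ with $0\leq j\leq n$. If $M$ is an $S$-module with $\dim M\leq n-a$, then $M^{\mathrm{st}}$ lies in the sum of those with $j\geq a$.
\end{itemize}

\subsection{\'Etale K-theory}
Let $\ell\geq 5$ be a prime invertible in $Q$ and put $\Lambda=\ZZ/\ell$. We need three theorems of Gabber on \'etale cohomology. In what follows $T$ is a closed subscheme of $\Spec Q$, and so is strictly henselian.
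\begin{itemize}
\item[(E1)] Let $\dim T=t$. The open subschemes and residue fields of $T$ have $\ell$-cohomological dimension at most $2t$, and $H^q_Z(T,\Lambda)=0$ for $q>2t$ and every closed $Z\subseteq T$ \cite[Expos\'e XVIII$_{\mathrm A}$]{ILO}.
\item[(E2)] If $Z$ has codimension at least $t$ in $\Spec Q$ then the local cohomology sheaves $\mathcal{H}^q_Z(\Lambda)$ vanish for $q<2t$. This is a consequence of absolute purity \cite[Expos\'e XVI]{ILO}.
\item[(E3)] If $Z$ has codimension at least $e$ in the complete intersection $X$ then $H^q_Z(X,\Lambda)=0$ for $q<e$. For the closed point of any local complete intersection this is \cite[Theorem~3.1.3]{CS}, a consequence of Gabber's affine Lefschetz theorem. The general case follows by noetherian induction on $Z$.
\end{itemize}

Let $K$ denote the K-theory spectrum of perfect complexes, and put
\begin{displaymath}
\KK=(L_{K(1)}K)/\ell,
\end{displaymath}
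which is mod $\ell$ K-theory with the Bott element inverted. By (E1) and Thomason's descent theorem, in the form of \cite[Theorem~1.3]{CM}, $\KK$ is an \'etale sheaf of spectra on $T$ and is the limit of its Postnikov tower (see also \cite{Th}). By rigidity \cite{Ga},\cite{Su} its homotopy sheaves are $\Lambda$ in even degrees and zero in odd degrees. So for $U$ open in $T$ and $Z$ closed in $U$ there is a convergent spectral sequence
\begin{equation}\label{eq_ss}
H^q_Z(U,\pi_j\KK)\Longrightarrow\pi_{j-q}\RG_Z(U,\KK),
\end{equation}
and likewise for the truncations of $\KK$. The map $K_0(k)\to\pi_0\KK(k)$ is reduction modulo $\ell$.

Finally we need an Adams operation at the level of spectra. Riou \cite[Section~5.3]{Ri} lifts the second Adams operation to the motivic K-theory spectrum with $2$ inverted. This gives an endomorphism $\Psi$ of the presheaf of spectra $K[1/2]$ on smooth $Q$-schemes. It acts on K-theory with supports, and on $\KK$ for every $\ell$. It fixes the unit and is multiplied by $2^a$ under the Thom isomorphism for $\mathbb{A}^a$, which has two standard consequences.
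\begin{itemize}
\item[(B1)] The operation $\Psi$ multiplies the class, with supports, of a Koszul complex on $a$ elements by $2^a$.
\item[(B2)] For $a\geq 0$ it acts on the sheaf $\pi_{2a}\KK$ as multiplication by $2^a$.
\end{itemize}
We shall not need any comparison between $\Psi$ and $\psi$.

\section{Filtrations of Grothendieck groups}\label{sec_filt}

Write $G(R)$ for the K-theory spectrum of $\Db(R)$. Since $Q$ is regular this is the K-theory of $\Spec Q$ with supports in $X$. Hence $\Psi$ acts on $G_0(R)[1/2]$, and for each $\ell$ there is a $\Psi$-equivariant map
\begin{displaymath}
\operatorname{cl}_\ell\colon G_0(R)[1/2]\longrightarrow\pi_0\big(L_{K(1)}G(R)/\ell\big)=\pi_0\RG_X(\Spec Q,\KK).
\end{displaymath}
Both sides are filtered. On the left let $F^a$ be spanned by the modules of dimension at most $n-a$. On the right let $\Fil^a$ be the image of $\pi_0\RG_X(\Spec Q,\tau_{\geq 2a}\KK)$. We begin by observing that $\Psi$ acts in the same way on the factors of the two filtrations. For the first this is an argument of Gillet and Soul\'e \cite{GS}.

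\begin{lem}\label{lem_adams}
For $a\geq 0$ we have $(\Psi-2^a)F^a\subseteq F^{a+1}$ and $(\Psi-2^a)\Fil^a\subseteq\Fil^{a+1}$. Moreover, $\Fil^{n+1}=0$.
\end{lem}
\begin{proof}
Let $\pp\in X$ have height $b\geq a$ in $Q$. Near $\pp$ the module $Q/\pp$ is resolved by a Koszul complex on $b$ elements. By (B1) the class $(\Psi-2^b)[Q/\pp]$, which has supports in $\mathcal{V}(\pp)$, vanishes at $\pp$. The localization sequence then puts it in $F^{b+1}$. This proves the first inclusion.

For the second use the fibre sequence $\tau_{\geq 2a+2}\KK\to\tau_{\geq 2a}\KK\to\Sigma^{2a}\pi_{2a}\KK$, on whose last term $\Psi-2^a$ is zero by (B2). The final claim follows from (E1) and the spectral sequence \eqref{eq_ss} for $\tau_{\geq 2n+2}\KK$.
\end{proof}

\begin{lem}\label{lem_fil}
Let $Z\subseteq X$ be closed of codimension at least $e\geq 1$, and let $M$ be a module with $\NP(M)\subseteq Z$. There is an integer $r$ such that, for every $\ell$,
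\begin{displaymath}
\operatorname{cl}_\ell\big([M]-r[R]\big)\in\Fil^{c+\lfloor e/2\rfloor}.
\end{displaymath}
\end{lem}
\begin{proof}
Put $i=\lfloor e/2\rfloor$, $U=X\setminus Z$ and $V=\Spec Q\setminus Z$. We write $\KK_X$ for the sheaf $\KK$ on $X$. The restriction of $M$ to $U$ is perfect, so it has a class $x\in\pi_0\KK_X(U)$.

If $e=1$ take $r=0$. If $e\geq 2$ then (E3) shows that $U$ is connected and that $H^q(U,\Lambda)=0$ for $0<q<e-1$, and we let $r$ be the rank of $M$ on $U$. The group $\pi_0(\tau_{<2i}\KK_X)(U)$ is built from subquotients of the $H^{2a}(U,\Lambda)$ with $0\leq a<i$. Of these only $H^0$ can be non-zero, and it records the rank modulo $\ell$. Thus in both cases $x-r$ lifts to $\pi_0(\tau_{\geq 2i}\KK_X)(U)$.

Let $\iota\colon X\to\Spec Q$ be the inclusion. Pushing forward perfect complexes defines a map of sheaves $\iota_*\KK_X\to\underline{\Gamma}_X\KK$ on $\Spec Q$, where $\underline{\Gamma}_X$ denotes the sheaf of derived sections with supports in $X$. Put $\mathcal{T}=\tau_{<2(i+c)}\KK$ and consider the composite
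\begin{displaymath}
\iota_*\tau_{\geq 2i}\KK_X\longrightarrow\iota_*\KK_X\longrightarrow\underline{\Gamma}_X\KK\longrightarrow\underline{\Gamma}_X\mathcal{T}.
\end{displaymath}
As $\iota_*$ is exact, the source has homotopy sheaves in degrees at least $2i$. By (E2) the target has homotopy sheaves in degrees at most $2(i+c-1)-2c=2i-2$. So the composite is null, and $[M]-r[R]$ has zero image in $\pi_0\RG_U(V,\mathcal{T})$.

The kernel of the restriction map
\begin{displaymath}
\pi_0\RG_X(\Spec Q,\mathcal{T})\longrightarrow\pi_0\RG_U(V,\mathcal{T})
\end{displaymath}
is a quotient of $\pi_0\RG_Z(\Spec Q,\mathcal{T})$. This group is zero by (E2), because $Z$ has codimension at least $e+c>i+c-1$ in $\Spec Q$. Hence $[M]-r[R]$ has zero image in $\pi_0\RG_X(\Spec Q,\mathcal{T})$, which is the assertion.
\end{proof}

\begin{defn}
A class in $G_0(R)_\QQ$ is \emph{negligible} if it is killed by every homomorphism $G_0(R)\to K_0(k)=\ZZ$ that is induced by a map of spectra $G(R)\to K(k)$.
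\end{defn}

For instance, if $F$ is a perfect complex with finite length homology then $\chi(F\otimes_R-)$ is such a homomorphism, by d\'evissage. So negligible classes are numerically trivial in the sense of Kurano \cite{Ku}. We can now prove our Lefschetz theorem.

\begin{thm}\label{thm_lefschetz}
Let $1\leq e\leq d$ and suppose $M$ has finite projective dimension at all primes of height less than $e$. Then in $G_0(R)_\QQ$ we have
\begin{displaymath}
[M]=r[R]+\nu+\mu,
\end{displaymath}
where $r\in\ZZ$, the class $\nu$ is negligible, and $\mu$ is a combination of modules of dimension at most $d-\lfloor e/2\rfloor$.
\end{thm}
\begin{proof}
Put $a_0=c+\lfloor e/2\rfloor$ and $\alpha=[M]-r[R]$, with $r$ as in Lemma~\ref{lem_fil}. The polynomials
\begin{displaymath}
P_0(t)=\prod_{0\leq a<a_0}(t-2^a)\quad\text{and}\quad P_1(t)=\prod_{a_0\leq a\leq n}(t-2^a)
\end{displaymath}
are coprime, so $u_0P_0+u_1P_1=D$ for some $u_0,u_1\in\ZZ[t]$ and some non-zero integer $D$. Define $\mu$ and $\nu$ by
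\begin{displaymath}
D\mu=(u_0P_0)(\Psi)\,\alpha\quad\text{and}\quad D\nu=(u_1P_1)(\Psi)\,\alpha .
\end{displaymath}
Then $\alpha=\nu+\mu$. By Lemma~\ref{lem_adams} we have $D\mu\in F^{a_0}$, so $\mu$ is as required.

By Lemmas~\ref{lem_adams} and~\ref{lem_fil} the class $\operatorname{cl}_\ell(D\nu)$ lies in $\Fil^{n+1}=0$ for every $\ell$. Given a map of spectra $\varphi\colon G(R)\to K(k)$, apply $L_{K(1)}(-)/\ell$ to it. We find that $\varphi(D\nu)\in\ZZ[1/2]$ is divisible by $\ell$. This holds for infinitely many primes, so $\varphi(\nu)=0$.
\end{proof}

There is a complementary statement for modules of small dimension, which will not be used later.

\begin{prop}\label{prop_half}
If $F$ is a perfect complex with finite length homology and $\dim M<d/2$, then $\chi(F\otimes_RM)=0$.
\end{prop}
\begin{proof}
Put $j=\lceil d/2\rceil$. By (E3) the class of $F$ in $\pi_0\RG_\mm(X,\KK)$ lifts to $\tau_{\geq 2j}\KK$. The scheme $T=\Spec(R/\operatorname{ann}M)$ has dimension less than $j$, so by (E1) this class restricts to zero in $\pi_0\RG_\mm(T,\KK)$. Tensoring with $M$ gives a map of spectra from the K-theory of $T$ with supports in $\mm$ to $K(k)$. Hence $\chi(F\otimes_RM)$ is divisible by every $\ell$.
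\end{proof}

\begin{rem}
For an isolated singularity the last two results show that $G_0(R)_\QQ$ is spanned, modulo numerical equivalence, by $R$ and the modules of dimension $\lceil d/2\rceil$. For cones over smooth projective varieties compare \cite{RS} and \cite{Ku}.
\end{rem}

\section{Weights of matrix factorizations}\label{sec_weights}

Our aim in this section is to transfer Theorem~\ref{thm_lefschetz} to matrix factorizations. We first show that a factorization supported at the closed point cannot see negligible classes. This is a variant of Walker's description of $\theta$ by a boundary map in K-theory \cite{WaTh}.

\begin{lem}\label{lem_spectra}
Let $\beta$ be a matrix factorization of $-f$ that is locally contractible outside $\mm$. The homomorphism $G_0(R)\to\ZZ$ sending $[M]$ to $\chi(M\otimes_Q\beta)$ is induced by a map of spectra $G(R)\to K(k)$.
\end{lem}
\begin{proof}
Regard $R\otimes_Q\beta$ as a homologically graded, $2$-periodic complex of free $R$-modules. Let $L$ be its brutal truncation in degrees $\geq 0$, and let $P\subseteq L$ be the subcomplex in degrees $0$ and $1$. Since $L/P\cong\Sigma^2L$ there is a triangle
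\begin{equation}\label{eq_tri}
\Sigma L\longrightarrow P\longrightarrow L\longrightarrow\Sigma^2L .
\end{equation}
On the punctured spectrum $U$ of $R$ the complex $L$ is quasi-isomorphic to a vector bundle in degree zero. Tensoring with \eqref{eq_tri} therefore gives a cofibre sequence of exact functors $\Db(R)\to\Db(U)$. Its outer terms differ by a suspension, so the additivity theorem provides a nullhomotopy of the composite
\begin{displaymath}
G(R)\xrightarrow{\;P\otimes-\;}G(R)\longrightarrow G(U).
\end{displaymath}
By localization and d\'evissage the fibre of the second map is $K(k)$. We thus obtain a map $\varphi\colon G(R)\to K(k)$.

To evaluate $\varphi$ on a module $M$, put $Y=L\otimes_RM$ and consider the soft truncations $W=\tau_{\leq 2}Y$ and $W'=\tau_{\leq 0}Y$. The maps $Y\to W\to W'$ are isomorphisms over $U$. The periodicity map $Y\to\Sigma^2Y$ is an isomorphism on homology in degrees $\geq 3$, so truncating it yields a triangle
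\begin{displaymath}
\Sigma W'\longrightarrow P\otimes_RM\longrightarrow W\longrightarrow\Sigma^2W'
\end{displaymath}
in $\Db(R)$. Over $U$ this is the tensor product of \eqref{eq_tri} with $M$.

Let $C$ be the fibre of $W\to W'$. Additivity gives paths in $G(R)$ from $[P\otimes_RM]$ to $[W]-[W']$, and from there to $[C]$. By naturality of these paths, their composite restricts over $U$, where $C$ vanishes, to the nullhomotopy defining $\varphi$. Hence $\varphi[M]$ is the class of the finite length complex $C$, namely
\begin{displaymath}
\len H_2(Y)-\len H_1(Y)=\chi(M\otimes_Q\beta).\qedhere
\end{displaymath}
\end{proof}

\begin{defn}
Suppose $Z\cap W=\{\mm\}$. A class $\alpha\in K^Z(Q,f)$ has \emph{weight at least $a$ relative to $W$} if there is an integer $J$ with the following property: for every $\beta\in K^W(Q,-f)$ the sequence
\begin{displaymath}
r\longmapsto\langle\psi^r\alpha,\beta\rangle\qquad(r\geq 0)
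\end{displaymath}
is a linear combination of the sequences $r\mapsto p^{jr}$ with $a\leq j\leq J$. The same definition applies with $f$ and $-f$ interchanged.
\end{defn}

\begin{lem}\label{lem_orth}
Suppose $\alpha\in K^Z(Q,f)$ has weight at least $a$ relative to $W$ and $\beta\in K^W(Q,-f)$ has weight at least $b$ relative to $Z$. If $a+b>n$ then $\langle\alpha,\beta\rangle=0$.
\end{lem}
\begin{proof}
Put $u(r,t)=\langle\psi^r\alpha,\psi^t\beta\rangle$. In each variable this function lies in a fixed finite dimensional space of exponentials. So it is a finite sum $\sum c_{ij}\,p^{ir+jt}$ with $i\geq a$ and $j\geq b$. By (A2) we have $u(r,r)=p^{nr}u(0,0)$. As every $i+j$ exceeds $n$, the linear independence of exponentials forces $u(0,0)=0$.
\end{proof}

To handle sets $W$ of positive dimension we shall deform $R$ and carry the module along. The proof that this is possible is a Newton iteration in the style of Elkik \cite{El}.

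\begin{lem}\label{lem_lift}
Let $M$ be an $R$-module. Let $g\in Q$ be a non-unit which is a non-zero-divisor on $R$, and suppose multiplication by $g$ on $M$ factors through a free $R$-module. Put
\begin{displaymath}
R'=Q[[w]]/(f+wg^2,f_2,\dots,f_c).
\end{displaymath}
Then $R'$ is a complete intersection with $R'/wR'=R$. There is an $R'$-module $M'$ such that $w$ is a non-zero-divisor on $M'$ and $M'/wM'\cong M$.
\end{lem}
\begin{proof}
The sequence $w,f+wg^2,f_2,\dots,f_c,g$ is regular on $Q[[w]]$, and hence so is any permutation of it. Thus $R'$ is a complete intersection on which $w$ and $g$ are non-zero-divisors.

Let $(F,\partial)$ be a resolution of $M$ by finite free modules, with augmentation $\epsilon$. By hypothesis there is a map $\sigma\colon M\to F_0$ with $\epsilon\sigma=g$. The chain map $g-\sigma\epsilon$ induces zero on $M$ and so is nullhomotopic. This gives a map $h$ of degree one with $\partial h+h\partial=g$ on $F_i$ for all $i\geq 1$.

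Lift the matrices of $\partial$ and $h$ to $Q/(f_2,\dots,f_c)$, and view the lifts as endomorphisms $D_1$ and $H$ of a graded free $R'$-module $F'$. In $R'$ we have $f=-wg^2$. Hence $D_1^2$ is divisible by $wg^2$, and $D_1H+HD_1\equiv g$ modulo $wg^2$ in degrees $\geq 1$.

Suppose inductively that $D_m$ has degree $-1$ and satisfies
\begin{displaymath}
D_m\equiv D_1 \pmod{wg}\quad\text{and}\quad D_m^2=w^mg^2E
\end{displaymath}
for some $E$. Then $E$ commutes with $D_m$, as $w$ and $g$ are non-zero-divisors. In degrees $\geq 1$ we can write $D_mH+HD_m=g(1+w\rho)$ for some $\rho$. Set
\begin{displaymath}
D_{m+1}=D_m-w^mgEH .
\end{displaymath}
Its square vanishes on $F'_0$ and $F'_1$ for degree reasons. In degrees $\geq 2$ we have
\begin{align*}
D_{m+1}^2&=w^mg^2E-w^mgE(D_mH+HD_m)+w^{2m}g^2(EH)^2\\
&=-w^{m+1}g^2E\rho+w^{2m}g^2(EH)^2,
\end{align*}
which is divisible by $w^{m+1}g^2$. This completes the inductive step.

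The $D_m$ converge $w$-adically to a differential on $F'$ that reduces to $\partial$ modulo $w$. The long exact sequence of $0\to F'\xrightarrow{w}F'\to F\to 0$ shows that $M'=H_0(F')$ has the required properties.
\end{proof}

\begin{prop}\label{prop_weight}
Let $M$ be a maximal Cohen--Macaulay $R$-module. Let $Z\subseteq X$ be a closed subset of codimension at least $e\geq 1$ containing $\NP(M)$, and let $W\subseteq\mathcal{V}(f)$ be a closed subset with $Z\cap W=\{\mm\}$. Then $M^{\mathrm{st}}\in K^Z(Q,f)$ has weight at least $c+\lfloor e/2\rfloor$ relative to $W$.
\end{prop}
\begin{proof}
We argue by induction on $\dim W$, for all rings as in Section~\ref{sec_prelim} at once.

Suppose first that $W=\{\mm\}$, and let $\beta\in K^W(Q,-f)$. By (A1) we may compute $\langle\psi^rM^{\mathrm{st}},\beta\rangle$ in $K^{\mathcal{V}(f)}(Q,f)$. There Theorem~\ref{thm_lefschetz} gives
\begin{displaymath}
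M^{\mathrm{st}}=\nu^{\mathrm{st}}+\mu^{\mathrm{st}},
\end{displaymath}
as $R^{\mathrm{st}}=0$. By (A3) the class $\mu^{\mathrm{st}}$ is a sum of eigenvectors with eigenvalues $p^j$, where $c+\lfloor e/2\rfloor\leq j\leq n$. It remains to see that $\langle\psi^r\nu^{\mathrm{st}},\beta\rangle=0$ for all $r\geq 0$. By (A3) the operator $\psi$ is invertible on $K^{\mathcal{V}(f)}(Q,f)$ and is a polynomial in its inverse. For $t\geq 0$, property (A2) and Lemma~\ref{lem_spectra} give
\begin{displaymath}
\langle\psi^{-t}\nu^{\mathrm{st}},\beta\rangle=p^{-nt}\langle\nu^{\mathrm{st}},\psi^t\beta\rangle=0,
\end{displaymath}
since $\nu$ is negligible. This settles the first case.

Now suppose $\dim W>0$. By prime avoidance there is a $g\in Q$ that vanishes on $Z$, is a non-zero-divisor on $R$, and does not vanish on any component of $W$. As $M$ is maximal Cohen--Macaulay it is locally free outside $Z$, so its stable endomorphism ring is supported on $Z$. After replacing $g$ by a power we may thus apply Lemma~\ref{lem_lift}. Let $R'$ and $M'$ be as in that lemma, and put $Q'=Q[[w]]$ and $f'=f+wg^2$. We identify $\Spec Q$ with $\mathcal{V}(w)\subseteq\Spec Q'$.

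The module $M'$ is maximal Cohen--Macaulay over $R'$. At a prime containing $w$ it is free if and only if $M$ is. So the set $Z'=\NP(M')\cup\{\mm\}$ satisfies $Z'\cap\mathcal{V}(w)\subseteq Z$. Hence $\dim Z'\leq\dim Z+1$, and $Z'$ has codimension at least $e$ in $\Spec R'$. Put $W'=W\cap\mathcal{V}(g)$. Then $\dim W'<\dim W$ and $Z'\cap W'=\{\mm\}$. By induction $M'^{\,\mathrm{st}}\in K^{Z'}(Q',f')$ has weight at least $c+\lfloor e/2\rfloor$ relative to $W'$.

Let $\beta$ be a factorization of $-f$ supported on $W$. Write $\kappa$ for the rank one factorization $(w,-g^2)$ of $-wg^2$ over $Q'$, and set $\beta'=\beta\otimes_Q\kappa$. This is a factorization of $-f'$ supported on $W'$. We claim that
\begin{equation}\label{eq_proj}
\langle\alpha',\beta'\rangle=\langle\alpha'/w\alpha',\beta\rangle
\end{equation}
for every factorization $\alpha'$ of $f'$ supported on $Z'$. Indeed, $Y=\alpha'\otimes_Q\beta$ is a factorization of $wg^2$. The complex $\alpha'\otimes_{Q'}\beta'$ is $Y\oplus Y\xi$, where $\xi$ is odd and
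\begin{displaymath}
d(y)=d_Yy-g^2y\xi,\qquad d(y\xi)=wy-(d_Yy)\xi .
\end{displaymath}
Its projection to $Y/wY$ is a chain map. The kernel $wY\oplus Y\xi$ is contracted by the homotopy sending $wy$ to $y\xi$ and $Y\xi$ to zero. This proves the claim.

Since $w$ is regular on $M'$ and on $Q'/(f')$, the reduction of $M'^{\,\mathrm{st}}$ modulo $w$ is $M^{\mathrm{st}}$. So (A1) and \eqref{eq_proj} give
\begin{displaymath}
\langle\psi^rM^{\mathrm{st}},\beta\rangle=\langle\psi^rM'^{\,\mathrm{st}},\beta'\rangle
\end{displaymath}
for all $r\geq 0$, and the right-hand side has the required form.
\end{proof}

\section{The vanishing theorem}

We now return to an arbitrary local complete intersection $R$ of dimension $d$ and codimension $c\geq 1$. It need not be complete or excellent, nor contain a field. The work of the previous sections gives our main result.

\begin{thm}\label{thm_main}
Let $M$ and $N$ be transverse $R$-modules and let $1\leq e,e'\leq d$. Suppose that $M$ has finite projective dimension at all primes of height less than $e$, and that $N$ has finite projective dimension at all primes of height less than $e'$. If
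\begin{displaymath}
\Big\lfloor\frac{e}{2}\Big\rfloor+\Big\lfloor\frac{e'}{2}\Big\rfloor>d-c
\end{displaymath}
then $\theta_R(M,N)=0$ and $h_R(M,N)=0$.
\end{thm}
\begin{proof}
We pass to the setting of Section~\ref{sec_prelim}. Taking a syzygy changes only the sign of the pairings and does not change $\NP$, so we may assume both modules are maximal Cohen--Macaulay. Put $Z=\NP(M)\cup\{\mm\}$ and $W=\NP(N)\cup\{\mm\}$.

By Proposition~\ref{prop_weight} the class $M^{\mathrm{st}}\in K^Z(Q,f)$ has weight at least $c+\lfloor e/2\rfloor$ relative to $W$. The same proposition, applied to the equations $-f,f_2,\dots,f_c$, shows that $N^{\mathrm{st}}\in K^W(Q,-f)$ has weight at least $c+\lfloor e'/2\rfloor$ relative to $Z$. By hypothesis the sum of these numbers exceeds $d+c=n$. Thus $\langle M^{\mathrm{st}},N^{\mathrm{st}}\rangle=0$ by Lemma~\ref{lem_orth}, and $\theta_R(M,N)=0$ by Lemma~\ref{lem_change} and \eqref{eq_theta}.

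The module $\Hom_R(M,R)$ satisfies the same hypotheses as $M$, so \eqref{eq_h} gives the statement for $h_R$.
\end{proof}

The case $e=e'=d$ contains the two conjectures from the introduction.

\begin{cor}\label{cor_conj}
Suppose that $c\geq 2$, or that $c=1$ and $d$ is even. Then $\theta_R$ and $h_R$ vanish on every pair of modules having finite projective dimension on the punctured spectrum. In particular, if $R$ has an isolated singularity they vanish identically.
\end{cor}
\begin{proof}
For $d\geq 1$ the hypothesis says exactly that $2\lfloor d/2\rfloor>d-c$. For $d=0$ the pairings are additive on $G_0(R)=\ZZ[k]$ and vanish on $[R]$, which is a non-zero multiple of $[k]$.
\end{proof}

One can trade the hypothesis on the first module for a bound on its dimension. For $c=1$ the following result contains the conjecture of Dao and Kurano.

\begin{thm}\label{thm_small}
Suppose $N$ has finite projective dimension on the punctured spectrum. Then $\theta_R(M,N)=0$ for every module $M$ with $\dim M<c+\lfloor d/2\rfloor$.
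\end{thm}
\begin{proof}
The case $d=0$ was treated above. Otherwise pass to the setting of Section~\ref{sec_prelim} and replace $N$ by a maximal Cohen--Macaulay syzygy. By Proposition~\ref{prop_weight} the class $N^{\mathrm{st}}\in K^{\{\mm\}}(Q,-f)$ has weight at least $c+\lfloor d/2\rfloor$ relative to $\mathcal{V}(f)$. By (A3) the class $M^{\mathrm{st}}\in K^{\mathcal{V}(f)}(Q,f)$ has weight at least $n-\dim M$ relative to $\{\mm\}$. Now apply Lemma~\ref{lem_orth}.
\end{proof}

\begin{ex}\label{ex_sharp}
Let $e,e'\leq d$ be odd positive integers with $\lfloor e/2\rfloor+\lfloor e'/2\rfloor=d-c$. Put $a=c+\lfloor e'/2\rfloor$ and $b=c+\lfloor e/2\rfloor$, so that $a+b=d+c$. Consider
\begin{displaymath}
Q=\mathbb{C}[[x_1,\dots,x_a,y_1,\dots,y_b]]\quad\text{and}\quad R=Q/(f_1,\dots,f_c),
\end{displaymath}
where the $f_i$ are general bilinear forms in $x$ and $y$. They form a regular sequence, since $x_1y_1,\dots,x_cy_c$ do. Let $M=R/(y)$ and $N=R/(x)$. Their supports meet only in $\mm$. By Hochster's formula \cite{Ho}, $\theta_S(M,N)$ is then Serre's intersection multiplicity over $Q$, and so $\theta_R(M,N)=1$.

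The ring $R$ is regular at each point of $\mathcal{V}(y)$ where the $c\times b$ matrix $(\partial f_i/\partial y_j)$ has rank $c$. This is a general matrix of linear forms in $x$, and $e\leq d$ means that $b-c+1\leq a$. So it drops rank in codimension $b-c+1$ in $\mathcal{V}(y)$, that is, in codimension $2(b-c)+1=e$ in $\Spec R$. Hence $M$ has finite projective dimension at the primes of height less than $e$. By symmetry the same holds for $N$ and $e'$.

Thus the inequality in Theorem~\ref{thm_main} cannot be weakened. Taking $e'=d$ gives $\dim M=c+\lfloor d/2\rfloor$, so the bound in Theorem~\ref{thm_small} is also attained.
\end{ex}

\section{Consequences for singularity categories}

Write $\tExt^i_R(M,N)$ for the group of maps $M\to\Sigma^iN$ in the singularity category of $R$. If $c+1$ consecutive such groups vanish then all of them do \cite{AB}. That the vanishing of the Euler pairing saves one degree was observed in \cite{DaoAs} and \cite{CD}, and we include the short argument.

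\begin{cor}\label{cor_rigid}
Let $M$ and $N$ satisfy the hypotheses of Theorem~\ref{thm_main} or of Corollary~\ref{cor_conj}. If $\tExt^i_R(M,N)=0$ for $c$ consecutive integers $i$, then $\tExt^i_R(M,N)=0$ for all $i\in\ZZ$.
\end{cor}
\begin{proof}
We may assume $R=Q/(f_1,\dots,f_c)$. Put $R_j=Q/(f_1,\dots,f_j)$. For $2\leq j\leq c$ the triangle $\Sigma M\to R_j\otimes^{\mathbf{L}}_{R_{j-1}}M\to M\to\Sigma^2M$ gives exact sequences
\begin{displaymath}
\tExt^{i}_{R_j}\longrightarrow\tExt^i_{R_{j-1}}\longrightarrow\tExt^{i-1}_{R_j}\longrightarrow\tExt^{i+1}_{R_j}\longrightarrow\tExt^{i+1}_{R_{j-1}},
\end{displaymath}
all evaluated at $(M,N)$. By descending induction there are $j$ consecutive zeros over $R_j$.

Over the hypersurface $R_1$ Tate cohomology is $2$-periodic. Its even and odd parts have equal length, by Lemma~\ref{lem_change} and the vanishing of $h_R(M,N)$. So it is zero. If it is zero over $R_{j-1}$ then the exact sequences show that it is $2$-periodic over $R_j$. Having two consecutive zeros, it vanishes there as well.
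\end{proof}

For example, over an isolated hypersurface singularity of even dimension every non-zero compact object $A$ of the singularity category satisfies $\Hom(A,\Sigma^iA)\neq 0$ for all $i$. For even $i\geq 0$ this holds over any complete intersection \cite[Corollary~6.2]{St}. For odd $i$ it fails in dimension one, as the module $R/(x)$ over $R=k[[x,y]]/(xy)$ shows.

\subsection{The associated spectral sequence}
We finish by interpreting the theorem in the setting of \cite[Section~7.1]{St}. Let $R$ be a quotient of a regular local ring and have an isolated singularity. Take the spectral sequence for the object $N$ and the functor $\Hom(M,-)$. Its $q$th row collects the contributions of the $q$-dimensional points of $\mathbb{P}^{c-1}_k$.

The even and odd parts of $\Ext_R^*(M,N)$ are graded modules over the ring of cohomology operators, and so define two coherent sheaves supported on $\mathbb{P}^{c-1}_k$. The entries of the top row are, alternately, the stalks of these sheaves at the generic point (see \cite{BW}). The lengths of the two stalks are the normalised leading coefficients of the Hilbert polynomials, and so differ by $h_R(M,N)$. Thus Corollary~\ref{cor_conj} says that all entries of the top row have the same length, unless $R$ is a hypersurface of odd dimension.

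This does not extend to the lower rows. Let $R=\mathbb{C}[[x,y,z]]/(xy,x^2+y^2+z^2)$, a reduced curve of codimension two, and let $M=R/(x)$. The resolution of $M$ has differentials $x$ and $y$ in alternation. So $\tExt^i_R(M,M)$ is zero for odd $i$ and has length two for even $i$, and it all comes from a single closed point of $\mathbb{P}^1$. The same example shows that $c$ cannot be replaced by $c-1$ in Corollary~\ref{cor_rigid}.

\end{document}
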